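\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{Migration of a concentrated vortex along a vorticity gradient\\ in inviscid incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Euler equations in an infinite channel, when a vortex of size $\eps$ and arbitrary profile is placed in a shear flow whose vorticity gradient is of size $\beta$. We describe the motion on times of order $1/\beta$, as $\eps$ and $\beta$ tend to zero independently. In the limit the vortex acts as a semi-permeable piston in a collisionless gas. We deduce that a vortex rotating against the shear climbs the gradient over a distance comparable to the width of the channel, whereas a vortex rotating with the shear stays at its height, in qualitative agreement with the predictions of Schecter and Dubin. The speed is not determined by the local gradient: for a vortex released at the foot of a slope we find an explicit law, driven by the vorticity difference with the starting point. Finally, for gradients of any size, we show that the initial displacement is of order $t^2\ln(1/t)$. The previous rigorous result concerned the acceleration at time zero.
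\end{abstract}

\section{Introduction}

This paper deals with the motion of a small intense vortex across the streamlines of a shear flow of non-constant vorticity.

The fluid fills the channel $\cS=\R\times(-1,1)$, with points $\bx=(x,y)$, and obeys the Euler equations
\begin{equation}\label{E}\tag{E}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \operatorname{div}u=0,\qquad \operatorname{curl}u=\omega,\qquad u_2=0\ \text{ on }\partial\cS .
\end{equation}
Simulations and experiments on electron plasmas \cite{SD1,SD2,KDDS} show that positive vortices move up the gradient of the background vorticity, and negative ones move down. A \emph{retrograde} vortex, which rotates against the shear, is much faster than a \emph{prograde} one. By a formal linearization, Schecter and Dubin \cite{SD1,SD2} obtained for a retrograde vortex a speed proportional to its circulation, to the local gradient and to a logarithm. Chavanis \cite{Cha} interprets this drift as the analogue of dynamical friction in stellar systems. The beta drift of cyclones \cite{Rez} is a closely related effect.

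Little has been proved about this motion. The interaction of a point vortex with a background is governed by the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. The long-time results that we know of, such as \cite{IJ,Mey,CW}, concern vortices which are initially surrounded by irrotational fluid. The closest work is by Flandoli, Palmieri and Viviani \cite{FPV}. They proved, on the torus, that a blob of size $\eps$ has at time zero an acceleration of order $|\ln\eps|$ along the gradient. Hence it moves in the expected direction on some time interval, which depends on $\eps$. They left open the description of the trajectory as $\eps\to0$, for which their simulations suggest an initial displacement of order $t^{3/2}$. To our knowledge, no displacement bounded below uniformly in $\eps$ had been established.

\medskip

We aim here at following the vortex over distances of order one, without any assumption on the shape of its core.

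\medskip

Let $G$ be the Green function of $-\Delta$ in $\cS$ with Dirichlet conditions, let $\nabla^\perp=(\partial_y,-\partial_x)$, $K=\nabla^\perp_{\bx}G$ and $K[q]=\int K(\cdot,\bx')q(\bx')\dd\bx'$. We consider solutions of \eqref{E} of the form $\omega=-1+\beta f+\gamma\rho$, where
\begin{equation}\label{sys}
\begin{cases}
\partial_tf+u\cdot\nabla f=0,\qquad \partial_t\rho+u\cdot\nabla\rho=0,\\
u=(y,0)+\beta K[f]+\gamma K[\rho],\\
f(0,\bx)=g(y),\qquad \rho(0,\cdot)=\rho_0 .
\end{cases}
\end{equation}
Here $0<\beta\le1$, $\gamma\neq0$ and $g$ is Lipschitz on $[-1,1]$. The background is thus a steady shear flow of vorticity $-1+\beta g(y)$. The vortex $\gamma\rho$ is retrograde with respect to the Couette flow $(y,0)$ if $\gamma>0$, and prograde if $\gamma<0$. We fix $Y_0\in(-1,1)$ and $M>0$, and assume only that
\begin{equation}\label{hyp}
\supp\rho_0\subset B\big((0,Y_0),\eps\big),\qquad 0\le\rho_0\le M\eps^{-2},\qquad\int\rho_0=1 .
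\end{equation}
The height of the vortex is $Y^{\eps,\beta}(t)=\int y\rho(t,\bx)\dd\bx$.

For $\beta=0$, a point vortex at height $Y$ travels horizontally at a speed $c(Y)$, and in its frame the velocity field is $\nabla^\perp H_Y$, where
\begin{equation}\label{cH}
c(Y)=Y-\frac\gamma8\tan\frac{\pi Y}2,\qquad H_Y(x,y)=\frac12\big(y-c(Y)\big)^2+\gamma G\big((x,y),(0,Y)\big).
\end{equation}
We set
\begin{equation}\label{s}
s(Y)=\Big(2\min_{|y|\le1}H_Y(0,y)\Big)^{1/2}\quad\text{if }\gamma>0\text{ and }|c(Y)|<1,\qquad s(Y)=0\quad\text{otherwise}.
\end{equation}
Fluid coming from far away at a height $y$ with $|y-c|<s$ cannot get past the vortex. It makes a U-turn and leaves at the height $2c-y$.

In the slow variables $\tau=\beta t$, $\xi=\beta x$, this leads to the following system for a bounded function $F(\tau,\xi,y)$ and a Lipschitz curve $(X,Y):[0,T]\to\cS$:
\begin{equation}\label{P}\tag{P}
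\begin{cases}
\partial_\tau F+y\,\partial_\xi F=0&\text{for }\xi\ne X(\tau),\\
F^+(\tau,y)=F^-(\tau,y)&\text{for }|y-c|>s,\\
F^\pm(\tau,c+\sigma)=F^\pm(\tau,c-\sigma)&\text{for }|\sigma|<s,\\
\displaystyle \dot X=c,\qquad\gamma\dot Y=2\int_0^{s}\sigma^2\big(F^-(\tau,c+\sigma)-F^+(\tau,c-\sigma)\big)\dd\sigma,\\
F(0,\xi,y)=g(y),\qquad (X,Y)(0)=(0,Y_0).
\end{cases}
\end{equation}
Here $c$ and $s$ are evaluated at $Y(\tau)$, and $F^\pm$ are the traces of $F$ at $\xi=X(\tau)\pm0$, defined in Section~\ref{sec:test}. The transport equation holds in the weak sense and the other relations almost everywhere. If $y$ is read as a velocity, \eqref{P} describes a free gas and a piston which reflects the slow particles and lets the fast ones through. Impermeable bodies in a free gas are studied in \cite{CLS,CMP}.

\begin{theo}\label{th:main}
Let $T>0$ and let $(f,\rho)$ solve \eqref{sys}, with $\rho_0$ satisfying \eqref{hyp}.
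\begin{itemize}
\item[$(i)$] There are $C_T,\eps_T>0$ such that for $\eps\le\eps_T$ and $\beta\le1$ one can find a $C^1$ function $X^{\eps,\beta}$ for which $z=(X^{\eps,\beta},Y^{\eps,\beta})$ satisfies
\[
\int_{|\bx-z(t)|>C_T/|\ln\eps|}\rho(t,\bx)\dd\bx\le\frac{C_T}{|\ln\eps|},\qquad 0\le t\le T/\beta .
\]
\item[$(ii)$] Every sequence of such solutions with $(\eps,\beta)\to(0,0)$ has a subsequence along which
\[
\big(\beta X^{\eps,\beta},Y^{\eps,\beta}\big)(\tau/\beta)\to(X,Y)(\tau)\ \text{ uniformly on }[0,T],\qquad f(\tau/\beta,\xi/\beta,y)\overset{*}{\rightharpoonup}F\ \text{ in }L^\infty,
\]
where $(X,Y,F)$ solves \eqref{P}.
\item[$(iii)$] If $\gamma<0$, then $\sup_{t\le T/\beta}|Y^{\eps,\beta}(t)-Y_0|\to0$ as $(\eps,\beta)\to(0,0)$.
\end{itemize}
\end{theo}

No relation between $\eps$ and $\beta$ is required. We turn to retrograde vortices. For $0<\gamma<16/\pi$ we have $c'>0$ exactly on $(-Y_*,Y_*)$, where $Y_*=\frac2\pi\arccos\sqrt{\pi\gamma/16}$. Note that $Y_*\to1$ as $\gamma\to0$. If all the incoming fluid were undisturbed, the force on the piston would be
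\[
D(Y)=2\int_0^{s(Y)}\sigma^2\big(g(c(Y)+\sigma)-g(c(Y)-\sigma)\big)\dd\sigma .
\]

\begin{theo}\label{th:climb}
Let $0<\gamma<16/\pi$, let $g$ be strictly increasing and let $-Y_*<Y_0<Y_1<Y_*$. If $\eps$ and $\beta$ are small enough, $Y^{\eps,\beta}$ reaches $Y_1$. The first time $t_1$ at which it does satisfies, as $(\eps,\beta)\to(0,0)$,
\[
\frac{3\gamma}{2(g(1)-g(-1))}\int_{Y_0}^{Y_1}\frac{\dd Y}{s(Y)^3}\le\liminf\beta t_1\le\limsup\beta t_1\le\gamma\int_{Y_0}^{Y_1}\frac{\dd Y}{D(Y)} .
\]
Every limit trajectory satisfies $\gamma\dot Y\ge D(Y)>0$ until it reaches $Y_1$, and $\gamma\dot Y=D(Y)+O(\tau^3)$ as $\tau\to0$.
\end{theo}

The force can be much larger than $D$. Indeed, the piston accelerates as it climbs, so it keeps hitting fluid that it has already reflected. In the following situation this effect can be computed exactly.

\begin{theo}\label{th:run}
Let $-1<a<Y_1<1$, and let $g$ be convex, zero on $[-1,a]$ and positive on $(a,1]$. Let $\gamma>0$ be small enough, and let $Y_0\in[\frac{a-1}2,a]$ satisfy
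\begin{equation}\label{foot}
a<c(Y_0)+s(Y_0)\le a+\tfrac1{10}s(Y_0).
\end{equation}
Then, as $(\eps,\beta)\to(0,0)$, $Y^{\eps,\beta}(\tau/\beta)$ converges to the solution of
\begin{equation}\label{ode}
\gamma\dot Y=\widehat D(Y):=2\int_0^{s(Y)}\sigma^2g\big(c(Y)+\sigma\big)\dd\sigma,\qquad Y(0)=Y_0,
\end{equation}
uniformly up to the time at which this solution reaches $Y_1$.
\end{theo}

Condition \eqref{foot} means that the zone of U-turns initially just touches the slope. We show in Lemma~\ref{lem:small} that $s^2\sim\gamma|\ln\gamma|/2\pi$ as $\gamma\to0$. At a height $Y>a$ where $g$ is differentiable, this gives
\[
\frac{D(Y)}\gamma\sim\frac{g'(Y)}{4\pi^2}\,\gamma|\ln\gamma|^2,\qquad\frac{\widehat D(Y)}\gamma\sim\frac{2g(Y)}{3(2\pi)^{3/2}}\,\gamma^{1/2}|\ln\gamma|^{3/2}.
\]
In the time $\tau$, the first quantity is the initial speed of a vortex released at height $Y$. It has one more logarithm than the speed given by the linear theory. The second is the much larger speed of a vortex arriving at the same height from the foot of the slope. So in our regime no law can give the speed in terms of the undisturbed background at the position of the vortex. Both mechanisms have been described formally in the theory of planetary migration, where they are called horseshoe drag \cite{Ward} and runaway migration \cite{MaPa}.

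Our last result concerns the early stage. It needs no smallness of the gradient, since every $C^2$ vorticity profile can be written as $-1+g$.

\begin{theo}\label{th:early}
Let $g\in C^2([-1,1])$, $\gamma\ne0$ and $\beta\in(0,1]$ be fixed. There are $C,t_0>0$ such that
\[
\limsup_{\eps\to0}\Big|Y^{\eps,\beta}(t)-Y_0-\frac{\beta\gamma g'(Y_0)}{16\pi}\,t^2\ln\frac1t\Big|\le Ct^2,\qquad0<t\le t_0 .
\]
\end{theo}

This answers in the channel the question of \cite{FPV}: the initial displacement does not behave like $t^\alpha$ for any $\alpha\in(1,2)$. A similar logarithm appears in formal expansions on the beta-plane \cite{Rez}.

Let us also say what is not proved. Our long-time results need a weak gradient and an infinite channel. They do not cover the limit $\gamma\to0$ at fixed $\beta$, for which the formula of \cite{SD1} was derived. We do not prove uniqueness for \eqref{P} in general, so Theorem~\ref{th:climb} rests on bounds valid for all its solutions.

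\medskip

The proof has three ingredients. First, the vortex stays concentrated because its energy nearly saturates a pointwise upper bound on its stream function. This argument goes back to Turkington \cite{Tur}; for data like \eqref{hyp} it is used for vortex rings in \cite{BCM} and for helical filaments in \cite{DLM}. It only shows that a fraction $O(1/|\ln\eps|)$ of the circulation is lost, which may be far larger than $\beta$. This is enough because we use the velocity of the vortex only through its $L^1$ norm. Second, the vertical velocity induced by the background is small on average, by an estimate of velocity averaging type \cite{GLPS}; see \cite{GL} for related damping results near the Couette flow. Third, we pass to the limit with test functions which are constant on the streamlines of $H_Y$.

Section~\ref{sec:frame} collects properties of $G$ and $H_Y$. In Section~\ref{sec:loc} we localize the vortex and prove Theorem~\ref{th:early}. We derive \eqref{P} in Section~\ref{sec:red} and study it in Section~\ref{sec:piston}. The proofs of Theorems~\ref{th:main}--\ref{th:run} are completed in Section~\ref{sec:end}.

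\medskip

\emph{Notation.} Integrals without a domain are over $\cS$, and $K_2$ is the vertical component of $K$. We write $m_\eps=1/|\ln\eps|$. Constants $C$ may depend on $T,g,M,Y_0$, and on $\gamma$ except in Lemmas~\ref{lem:small} and~\ref{lem:J}. They never depend on $\eps$, $\beta$ or $\rho_0$.

\section{The channel framework}\label{sec:frame}

\subsection{Known facts on the Biot--Savart law and the Cauchy problem}

The Green function of the channel is
\[
G(\bx,\bx')=\frac1{4\pi}\ln\bigg(1+\frac{2\cos\frac{\pi y}2\cos\frac{\pi y'}2}{\cosh\frac{\pi(x-x')}2-\cos\frac{\pi(y-y')}2}\bigg).
\]
It is nonincreasing in $|x-x'|$, and $\int G(\bx,\bx')\dd\bx'\le C$. With $d(\bx)=1-|y|$, we have
\begin{equation}\label{kernel}
0\le G\le\frac1{2\pi}\ln\Big(1+\frac{2d(\bx)}{|\bx-\bx'|}\Big),\qquad|K|\le\frac{Ce^{-|x-x'|}}{|\bx-\bx'|},\qquad K_2(\bx,\bx')=-K_2(\bx',\bx).
\end{equation}
The first bound follows by comparison with a half-plane. In particular $K[\cdot]$ is bounded on $L^1$ and on $L^\infty$, and $\bx'\mapsto K(\cdot,\bx')$ is bounded and continuous with values in $L^1$. Also $K_2[g]=0$.

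We write $G=-\frac1{2\pi}\ln|\bx-\bx'|+h(\bx,\bx')$. The function $h$ is smooth and symmetric on $\cS\times\cS$, and $h(\bx,\bx)=\frac1{2\pi}\ln(\frac4\pi\cos\frac{\pi y}2)$. Hence
\begin{equation}\label{dec}
K=K_0(\bx-\bx')+\nabla_\bx^\perp h,\qquad K_0(\bx)=\frac{(-y,x)}{2\pi|\bx|^2},\qquad(\nabla^\perp_\bx h)(\bx,\bx)=\Big(-\frac18\tan\frac{\pi y}2,0\Big).
\end{equation}
If $d(\bx)$ or $d(\bx')$ is bounded below, $\nabla_\bx h$ is bounded.

Since $K[\cdot]$ maps $L^\infty$ to bounded log-Lipschitz fields, Yudovich's theory \cite{Yud} applies to \eqref{sys}. There is a unique global solution such that $\zeta=f-g$ and $\rho$ belong to $L^\infty_{\rm loc}(\R_+;L^1\cap L^\infty)$. Both $f$ and $\rho$ are transported by an area-preserving flow $\Phi_t$. Thus $|f|\le\|g\|_\infty$, and $\rho(t)$ is a probability density bounded by $M\eps^{-2}$.

\subsection{Streamlines around a point vortex}

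The next lemma provides two barriers: a vertical one for the low levels of $H_Y$, and a horizontal one for the high levels.

\begin{lemma}\label{lem:barrier}
The function $s$ is continuous on $(-1,1)$, and positive where $\gamma>0$ and $|c|<1$. Moreover, for each $Y$:
\begin{itemize}
\item[$(a)$] if $s>0$, then $[c-s,c+s]\subset[-1,1]$ and $H_Y\ge s^2/2$ on $\{x=0\}$;
\item[$(b)$] there is $y_*\in[c-s,c+s]$ such that, for any $\kappa>0$ and any $Y'$ close enough to $Y$, we have $H_{Y'}\le s(Y)^2/2+\kappa$ on $\cS\cap\{y=y_*\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma>0$ and $|c|<1$. The function $(Y,y)\mapsto H_Y(0,y)$ is continuous with values in $(0,+\infty]$, and $H_Y(0,\pm1)=\frac12(1\mp c)^2$. So $0<s\le1-|c|$, which gives $(a)$ and the continuity of $s$. Let $y_*$ be a minimizer in \eqref{s}. Then $y_*\neq Y$, and $|y_*-c|\le s$ since $G\ge0$. The inequality $H_{Y'}(x,y_*)\le H_{Y'}(0,y_*)$ gives $(b)$.

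In the other cases take $y_*=c(Y)$. Either the line $\{y=y_*\}$ misses $\cS$, or $\gamma<0$ and $H_{Y'}\le\frac12(c(Y)-c(Y'))^2$ on it.
\end{proof}

\begin{lemma}\label{lem:small}
Let $I\subset(-1,1)$ be a compact interval. For small $\gamma>0$, $s$ is Lipschitz on $I$, and uniformly on $I$
\[
s^2=\frac\gamma{2\pi}|\ln\gamma|+O(\gamma),\qquad|s'|\le\frac{Cs}{|\ln\gamma|}.
\]
\end{lemma}

\begin{proof}
Fix $r_0>0$ smaller than the distance from $I$ to $\{\pm1\}$. We have $c(Y)-Y=O(\gamma)$ in $C^2(I)$. Hence, for $|r|\le r_0$,
\[
H_Y(0,Y+r)=\frac{r^2}2-\frac\gamma{2\pi}\ln|r|+e(Y,r),\qquad|e|+|\partial_Ye|\le C\gamma .
\]
The sum of the first two terms has minimum $\frac\gamma{4\pi}|\ln\gamma|+O(\gamma)$. For $|r|>r_0$ we have $H_Y(0,Y+r)\ge r_0^2/4$, so these values of $r$ play no role in \eqref{s}. This proves the first formula and the bound $|(s^2)'|\le C\gamma$, from which the second follows.
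\end{proof}

\section{Localization of the vortex}\label{sec:loc}

In this section we write $Y$ for $Y^{\eps,\beta}$, and $t$ ranges over $[0,T/\beta]$. By the antisymmetry of $K_2$,
\begin{equation}\label{Ydot}
\dot Y=\beta\int\rho\,K_2[f]=-\beta\int f\,K_2[\rho],\qquad\text{so that}\quad|\dot Y|\le C\beta .
\end{equation}

\subsection{Estimates on the energy}

\begin{lemma}\label{lem:energy}
For small $\eps$, we have $\beta\|\zeta(t)\|_{L^1}\le C$ and $2\pi\iint G(\bx,\bx')\rho(t,\bx)\rho(t,\bx')\ge|\ln\eps|-C$.
\end{lemma}

\begin{proof}
Let $q=\beta\zeta+\gamma\rho$. Then $u_2=K_2[q]$ and $\partial_t\zeta+u\cdot\nabla\zeta=-g'u_2$. Therefore
\[
\|\zeta(t)\|_{L^1}\le C\int_0^t\big(1+\beta\|\zeta\|_{L^1}\big)\dd t',
\]
and Gronwall's lemma gives the first bound.

Let $\Psi_0(y)=y^2/2+\beta\int G(\bx,\bx')g(y')\dd\bx'$ and $\Psi=\Psi_0+\int G(\cdot,\bx')q(\bx')\dd\bx'$, so that $u=\nabla^\perp\Psi$. We claim that
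\[
\mathcal E=\frac12\iint G(\bx,\bx')q(\bx)q(\bx')+\int\Psi_0\,q
\]
is constant. We have $\partial_tq=-\operatorname{div}(uq)+\beta g'\partial_x\Psi$, where $uq$ and $\partial_x\Psi$ are bounded in $L^1\cap L^2$ locally in time. So $\mathcal E$ is locally Lipschitz and
\[
\dot{\mathcal E}=\int q\,u\cdot\nabla\Psi+\beta\int g'(y)\Psi\partial_x\Psi .
\]
The first integrand is zero. The second integral vanishes because $\Psi\to\Psi_0(y)$ as $x\to\pm\infty$.

By the first bound and $|\zeta|\le C$, all the terms of $\mathcal E$ other than $\frac{\gamma^2}2\iint G\rho\rho$ are bounded by $C$. Finally $2\pi\iint G\rho_0\rho_0\ge|\ln\eps|-C$ by \eqref{hyp}.
\end{proof}

\subsection{Weak localization and horizontal motion}

\begin{prop}\label{prop:loc}
There is $d_0>0$ such that, for $\eps$ small and $\beta\le1$, we have $|Y|\le1-d_0$. Moreover there is $X\in C^1([0,T/\beta])$ such that, with $z=(X,Y)$,
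\begin{equation}\label{loc}
\int_{|\bx-z|>Cm_\eps}\rho\le Cm_\eps,\qquad|X(0)|\le Cm_\eps,\qquad|\dot X-c(Y)|\le C(\beta+m_\eps).
\end{equation}
Consequently, uniformly in $\beta$ and $t$,
\begin{equation}\label{L1}
\big\|K[\rho(t)]-K(\cdot,z(t))\big\|_{L^1}\to0\qquad\text{as }\eps\to0 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:energy}, for each $t$ there is a point $\bar\bx=(\bar x,\bar y)$ where $2\pi\int G(\bar\bx,\cdot)\rho\ge|\ln\eps|-C$. Let $d=d(\bar\bx)$ and let $m$ be the mass of $\rho$ outside $B(\bar\bx,\sqrt\eps)$. We have
\[
\ln\Big(1+\frac{2d}r\Big)\le\ln\Big(1+\frac{2d}\eps\Big)+\ln^+\frac\eps r,\qquad\int\ln^+\frac\eps{|\bx-\bar\bx|}\,\rho\le\frac{\pi M}2 .
\]
Together with \eqref{kernel}, this yields
\[
|\ln\eps|-C\le(1-m)\ln\Big(1+\frac{2d}\eps\Big)+m\ln\frac3{\sqrt\eps}.
\]
Using $d\le1$ we first get $m\le Cm_\eps$. Then $\ln(1+2d/\eps)\ge|\ln\eps|-C$, so that $d\ge2d_0$ for a constant $d_0>0$. Since $|Y-\bar y|\le Cm_\eps$, we obtain $|Y|\le1-d_0$.

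The lost vorticity may travel far, so we define $X$ as a truncated barycenter. Let $b\in C_c^\infty(B(0,d_0/2))$ satisfy $b(\bx)=x$ on $B(0,d_0/4)$, and set
\[
\mathcal B(t,X)=\int b\big(\bx-(X,Y(t))\big)\rho(t,\bx)\dd\bx .
\]
For $|X-\bar x|\le d_0/8$ we have $\mathcal B=\bar x-X+O(m_\eps)$ and $\partial_X\mathcal B=-1+O(m_\eps)$. So $\mathcal B(t,\cdot)$ has a unique zero $X(t)$ in this interval, and $X(t)=\bar x+O(m_\eps)$. Since $\rho$ is weakly continuous in time, the points $\bar\bx$ at nearby times are at distance at most $3\sqrt\eps$. Hence $X$ is $C^1$ by the implicit function theorem. The first two bounds in \eqref{loc} follow.

We now differentiate the identity $\mathcal B(t,X(t))=0$. As $\int\nabla b(\bx-z)\rho=(1,0)+O(m_\eps)$, we get
\[
(1+O(m_\eps))\dot X=\int\nabla b(\bx-z)\cdot u\,\rho+O(m_\eps).
\]
In the integral, $(y,0)$ contributes $Y+O(m_\eps)$ and $\beta K[f]$ contributes $O(\beta)$. By \eqref{dec}, the regular part of $\gamma K[\rho]$ contributes $-\frac\gamma8\tan\frac{\pi Y}2+O(m_\eps)$. The singular part gives
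\[
\frac\gamma2\iint\big(\nabla b(\bx-z)-\nabla b(\bx'-z)\big)\cdot K_0(\bx-\bx')\,\rho(\bx)\rho(\bx').
\]
The kernel here is bounded, and vanishes when both points are in $B(z,d_0/4)$. So this term is $O(m_\eps)$, which proves \eqref{loc}. Finally, \eqref{L1} follows from \eqref{loc} and the continuity of $\bx'\mapsto K(\cdot,\bx')$ in $L^1$, which is uniform away from the walls by translation invariance.
\end{proof}

\subsection{The early stage}

\begin{proof}[Proof of Theorem~\ref{th:early}]
We use the above with $T=1$. Let $\eta(t,\bx)$ be the vertical displacement at time $t\le1$ of the particle starting at $\bx$. Then $|\eta|\le2$, and $\|\eta\|_{L^1}\le Ct$ since $\|u_2\|_{L^1}\le C$. We have the momentum identity
\begin{equation}\label{mom}
\gamma\big(Y(t)-Y_0\big)=\beta\int N(t,\bx)\dd\bx,\qquad N=\int_y^{y+\eta}\big(g(y')-g(y)\big)\dd y'=\tfrac12g'(y)\eta^2+O(|\eta|^3).
\end{equation}
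Indeed, the time derivative of the right-hand side is $-\beta\int\zeta u_2=\beta\gamma\int\rho K_2[\zeta]$, which equals $\gamma\dot Y$ by \eqref{Ydot}.

By \eqref{dec} and \eqref{L1},
\[
u=\gamma K_0(\cdot-z)+u^b+r,\qquad|u^b|\le C,\qquad\sup_{t\le1}\|r\|_{L^1}\to0\ \text{ as }\eps\to0 .
\]
Fix a small $t$, and call $\bx$ good if $\int_0^t|r(t',\Phi_{t'}(\bx))|\dd t'\le t$. The measure of the other points tends to $0$ with $\eps$, and $N$ is bounded, so they may be disregarded.

Let $z_0=(0,Y_0)$ and $\varrho=|\bx-z_0|$. For $\eps$ small, $|z(t')-z_0|\le Ct$ for all $t'\le t$. Since $K_0(\bx)\cdot\bx=0$ and $|\dot z|\le C$, a good particle satisfies
\[
\big||\Phi_{t'}(\bx)-z(t')|-\varrho\big|\le Ct,\qquad t'\le t .
\]
If $\varrho\le\sqrt t$, this gives $|\eta|\le C\sqrt t$, so this region contributes $O(t^2)$ to $\int N$. If $\varrho\ge\sqrt t$, the particle stays at distance at least $\varrho/2$ from $z$, and so $|\Phi_{t'}(\bx)-\bx|\le Ct(1+1/\varrho)$. In particular the region $\varrho\ge d_0$ contributes at most $Ct\|\eta\|_{L^1}\le Ct^2$.

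For $\sqrt t\le\varrho\le d_0$ we use $|K_0(\bx)-K_0(\bx')|=|\bx-\bx'|/(2\pi|\bx||\bx'|)$ and find
\[
\eta=\frac{\gamma t\,x}{2\pi\varrho^2}+O\Big(\frac{t^2}{\varrho^3}+t\Big),\qquad N=\frac{g'(Y_0)\gamma^2t^2x^2}{8\pi^2\varrho^4}+O\Big(\frac{t^3}{\varrho^4}+\frac{t^2}\varrho\Big).
\]
The integral of the last expression over this annulus is $\frac{g'(Y_0)\gamma^2}{16\pi}t^2\ln\frac1t+O(t^2)$. We conclude with \eqref{mom}.
\end{proof}

\section{Reduction to a piston problem}\label{sec:red}

\subsection{The vertical velocity of the background}

The field $\beta K_2[f]$ acts during a time of order $1/\beta$, so it could displace the whole background. We show that it is negligible on average.

\begin{lemma}\label{lem:mix}
For every $R>0$, uniformly in $\eps$,
\[
\beta^2\int_0^{T/\beta}\!\!\int_{|x|<R/\beta}|K_2[f]|^2\dd\bx\dd t\to0\qquad\text{as }\beta\to0 .
\]
\end{lemma}

\begin{proof}
Fix $\Lambda\ge1$. We claim that there is $\delta>0$ with the following property, in which $C$ is independent of $\Lambda$. If $|f|\le\|g\|_\infty$ and $f$ is transported by a divergence-free field $(y,0)+v$ tangent to $\partial\cS$, then
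\begin{equation}\label{claim}
\int_0^\Lambda\!\!\int_{|x|<1/\delta}|v|\le\delta\quad\Longrightarrow\quad\int_0^\Lambda\!\!\int_{0<x<\Lambda}|K_2[f]|^2\le C\Lambda+1 .
\end{equation}
Otherwise there are counterexamples $f_k$ with $\delta_k\to0$, and we may assume that $f_k(0)\overset*\rightharpoonup f_0$. Testing the equation on $[0,t]$ with $(t',x,y)\mapsto\phi(x+(t-t')y,y)$, for $\phi\in C^\infty_c(\cS)$, shows that $f_k(t)\overset*\rightharpoonup f_0(x-ty,y)$ for each $t$. So $K_2[f_k]$ converges pointwise and boundedly, and Lemma~\ref{lem:free} gives a contradiction.

Cover the domain of integration in $(t,x)$ by $O(\Lambda^{-2}\beta^{-2})$ disjoint squares of side $\Lambda$. We apply \eqref{claim} to each of them after a translation, with $v=\beta K[f]+\gamma K[\rho]$. For $\beta$ small, the first term contributes at most $\delta/2$ to the hypothesis. Since $\|K[\rho(t)]\|_{L^1}\le C$ at all times, the second contributes more than $\delta/2$ for at most $C(\Lambda,\delta)/\beta$ squares. On those squares we use $|K_2[f]|\le C$. Hence the upper limit in the statement is at most $C(R)/\Lambda$, and $\Lambda$ is arbitrary.
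\end{proof}

\subsection{Test functions adapted to the streamlines}\label{sec:test}

Take a sequence of solutions with $(\eps_n,\beta_n)\to(0,0)$, and denote by $(X_n,Y_n)$ the curves of Proposition~\ref{prop:loc}. We omit the index $n$ on $\beta$, $f$ and $\rho$. By \eqref{Ydot} and \eqref{loc}, after extraction,
\[
(\beta X_n,Y_n)(\tau/\beta)\to(X,Y)(\tau),\qquad\dot X_n(\tau/\beta)\to\dot X(\tau)=c(Y(\tau))
\]
uniformly, with $Y$ Lipschitz, $|Y|\le1-d_0$ and $(X,Y)(0)=(0,Y_0)$. We may also assume that $f(\tau/\beta,\xi/\beta,y)\overset*\rightharpoonup F$. In this subsection we view $F$ as a function of $(\tau,p,y)$, where $p=\xi-X(\tau)$, and we set $\mathcal L=\partial_\tau+(y-c)\partial_p$.

We call $\varphi(\tau,x,y)$ \emph{admissible} if it is bounded and Lipschitz, if $\sup_\tau\|\partial_x\varphi\|_{L^1(\cS)}<\infty$, and if $(\varphi,\partial_\tau\varphi)\to(\varphi^\pm,\partial_\tau\varphi^\pm)$ as $x\to\pm\infty$ for almost every $(\tau,y)$. We then write $\varphi^\infty(\tau,p,y)=\varphi^\pm(\tau,y)$ for $\pm p>0$.

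\begin{lemma}\label{lem:test}
Let $\varphi$ be admissible and $\chi\in C_c^\infty([0,T)\times\R)$. Then
\begin{equation}\label{limit}
\iiint_{p\ne0}F\,\mathcal L(\chi\varphi^\infty)+\iint g\,\chi\varphi^\infty\big|_{\tau=0}=-\lim_{n\to\infty}\beta\int_0^{T/\beta}\!\!\int f\,\chi\,\nabla^\perp H_{Y(\beta t)}\cdot\nabla\varphi\dd\bx\dd t .
\end{equation}
On the right, $x$ is measured from $X_n(t)$, $\chi$ is evaluated at $(\beta t,\beta x)$ and $\varphi$ at $(\beta t,x,y)$.
\end{lemma}

\begin{proof}
In the frame of $X_n$, the function $f$ is transported by
\[
\nabla^\perp H_{Y(\beta t)}+\big(c(Y(\beta t))-\dot X_n,0\big)+\beta K[f]+r_n,
\]
where $\sup_t\|r_n\|_{L^1}\to0$ by \eqref{L1} and the uniform convergence of $Y_n$. We test the equation with $\phi=\chi(\beta t,\beta x)\varphi(\beta t,x,y)$ and multiply by $\beta$. Note that $|\nabla\phi|\le C$, that $\|\partial_x\phi\|_{L^1(\cS)}\le C$, and that the time interval has length $T/\beta$. So the terms coming from $r_n$, from $c-\dot X_n$ and from the horizontal component of $\beta K[f]$ tend to zero. The term coming from $\beta K_2[f]$ is at most $C\beta^2\iint_{\supp\phi}|K_2[f]|$. It tends to zero by Lemma~\ref{lem:mix} and the Cauchy--Schwarz inequality.

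We are left with the initial term and with
\[
\partial_t\phi+\nabla^\perp H_Y\cdot\nabla\phi=\beta\big(\partial_\tau(\chi\varphi)+(y-c)\varphi\,\partial_p\chi\big)+\beta\gamma\,\varphi\,\partial_p\chi\,\partial_yG+\chi\nabla^\perp H_Y\cdot\nabla\varphi .
\]
The middle term contributes $O(\beta)$, since $\partial_yG$ is integrable. In the variables $(\tau,p)=(\beta t,\beta x)$, the expression in parentheses converges in $L^1$ to $\mathcal L(\chi\varphi^\infty)$, while $f$ converges weakly-$*$ to $F$. The initial term converges in the same way.
\end{proof}

\begin{prop}\label{prop:P}
The triple $(X,Y,F)$ solves \eqref{P}.
\end{prop}

\begin{proof}
\emph{Free transport.} Take $\varphi=\varphi(y)$ and $\chi$ vanishing near $p=0$. Then $\nabla^\perp H_Y\cdot\nabla\varphi=-\gamma\varphi'\partial_xG$ is exponentially small on the support of $\chi$. So \eqref{limit} gives $\mathcal LF=0$ for $p\ne0$, with initial value $g$.

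\emph{Traces.} Near a point $(\tau,0,y)$ with $y\neq c$, the functions $(\xi-y\tau,p,y)$ form $C^1$ coordinates. In these coordinates the equation says that $F$ does not depend on $p$ on either side of $p=0$. This defines $F^\pm$ almost everywhere. As $F$ is bounded and $\{y=c\}$ is a null set, $F(\cdot,p,\cdot)\to F^\pm$ in $L^1$ as $p\to\pm0$. Cutting off in $p$, we obtain for $\chi\in C^\infty_c((0,T)\times\R)$ that the left-hand side of \eqref{limit} equals
\begin{equation}\label{green}
\iint\chi(\tau,0)\,(y-c)\,\big(F^-\varphi^--F^+\varphi^+\big)\dd y\dd\tau .
\end{equation}

\emph{Reflection and transmission.} Let $\vartheta\in C_c^\infty(0,\infty)$. The function $\vartheta(H_{Y(\tau)})$ vanishes near the singularity of $H_{Y(\tau)}$, and it is admissible with $\varphi^\pm=\vartheta(\frac12(y-c)^2)$. Fix $\tau_0$, set $s_0=s(Y(\tau_0))$, and let $\chi$ be supported in a short time interval around $\tau_0$, depending on $\vartheta$.

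Suppose that $\supp\vartheta\subset(0,s_0^2/2)$. By Lemma~\ref{lem:barrier}$(a)$, $\vartheta(H_{Y(\tau)})$ vanishes on $\{x=0\}$ for $\tau$ near $\tau_0$. So $\varphi=\vartheta(H_{Y(\tau)})\one_{\pm x>0}$ is admissible for these times, and $\nabla^\perp H_Y\cdot\nabla\varphi=0$. By \eqref{limit} and \eqref{green},
\[
\iint\chi(\tau,0)\,\sigma\,\vartheta(\sigma^2/2)\,F^\pm(\tau,c+\sigma)\dd\sigma\dd\tau=0 .
\]
Since $\tau_0,\vartheta,\chi$ are arbitrary, $F^\pm(\tau,c+\sigma)$ is even in $\sigma$ for $|\sigma|<s$.

Suppose instead that $\supp\vartheta\subset(s_0^2/2,\infty)$, and let $y_*$ be given by Lemma~\ref{lem:barrier}$(b)$ at $Y(\tau_0)$. For $\tau$ near $\tau_0$, the function $\varphi=\vartheta(H_{Y(\tau)})\one_{\pm(y-y_*)>0}$ is admissible and satisfies $\nabla^\perp H_Y\cdot\nabla\varphi=0$. As $|y_*-c(Y(\tau_0))|\le s_0$, both its limits equal $\vartheta(\frac12(y-c)^2)\one_{\pm(y-c)>0}$. The same argument gives $F^+=F^-$ for $|y-c|>s$.

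\emph{Force.} Take $\varphi=y$, so that $\nabla^\perp H_Y\cdot\nabla\varphi=\gamma K_2(\cdot,(0,Y))$. This kernel is integrable, so on the right of \eqref{limit} we may replace $\chi(\beta t,\beta x)$ by $\chi(\beta t,0)$. By \eqref{L1} we may then replace the kernel by $\gamma K_2[\rho]$. By \eqref{Ydot}, the right-hand side equals $\gamma\int\chi(\tau,0)\dot Y\dd\tau$. Comparing with \eqref{green}, we get
\[
\gamma\dot Y=\int_{-1}^1y(y-c)(F^--F^+)\dd y .
\]
By the previous step, the integrand vanishes for $|y-c|>s$, and $F^\pm$ are even about $c$ for $|y-c|<s$. This gives the force in \eqref{P}.
\end{proof}

\section{Study of the piston problem}\label{sec:piston}

In this section $(X,Y,F)$ is any solution of \eqref{P} on $[0,T]$, with $0<\gamma<16/\pi$. We write $w(\tau)=c(Y(\tau))$ for the velocity of the piston.

\subsection{Characteristics}

A \emph{particle} moves at a constant velocity $y$ until it meets the piston. It then goes through if $|y-w|>s$, and is reflected with velocity $2w-y$ if $|y-w|<s$. Let $F^{\rm in}(\tau,y)$ be the incoming trace, equal to $F^-$ if $y>w$ and to $F^+$ if $y<w$.

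\begin{lemma}\label{lem:char}
For almost every $(\tau,y)$, the particle arriving at the piston at time $\tau$ with velocity $y$ has met it finitely many times before. Moreover $F^{\rm in}(\tau,y)=g(v)$, where $v$ is the velocity of this particle at time $0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the finite measure $|y-w(\tau)|\dd\tau\dd y$. Let $\mathcal R(\tau,y)=(\tau,2w-y)$ if $|y-w|<s$, and $\mathcal R(\tau,y)=(\tau,y)$ otherwise. This map preserves $\nu$, and by \eqref{P} the outgoing trace is $F^{\rm in}\circ\mathcal R$.

The $C^1$ map $(\tau,y)\mapsto(X(\tau)-y\tau,y)$ gives the line followed by the particle, and its Jacobian is $|y-w|$. By Sard's theorem, almost every line meets the piston transversally, hence finitely many times. Also, null sets of lines correspond to $\nu$-null sets.

Follow the line backward from $(\tau,y)$. If it reaches time $0$ without meeting the piston, then $F^{\rm in}(\tau,y)=g(y)$. Otherwise let $\tau'<\tau$ be the previous meeting time and $\mathcal T(\tau,y)=\mathcal R(\tau',y)$, so that $F^{\rm in}=F^{\rm in}\circ\mathcal T$. The map $\mathcal T$ is injective, preserves $\nu$ and strictly decreases the time. Let $E$ be the set on which all its iterates are defined. Then $\mathcal T(E)\subset E$, and these two sets have the same measure. So $\int_E\tau\circ\mathcal T\dd\nu=\int_E\tau\dd\nu$, which forces $\nu(E)=0$.
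\end{proof}

\subsection{Monotonicity of the motion}

\begin{prop}\label{prop:mono}
Let $g$ be nondecreasing, let $-Y_*<Y_0<Y_1<Y_*$, and assume that $D>0$ on $[Y_0,Y_1]$. Let $\bar\tau$ be the first time at which $Y=Y_1$, or $\bar\tau=T$ if there is none. Then, almost everywhere on $[0,\bar\tau]$,
\[
\gamma\dot Y\ge D(Y)\qquad\text{and}\qquad F^-(\tau,y)=g(y)\ \text{ for }y>w(\tau).
\]
Moreover $\gamma\dot Y=D(Y)+O(\tau^3)$.
\end{prop}

\begin{proof}
Suppose that $Y$ is nondecreasing on $[0,\tau_1]$ for some $\tau_1\in[0,\bar\tau]$. Then so is $w$. Let $A$ be a Lipschitz constant of $w$ on $[0,T]$. Consider a particle arriving at some time $\tau$ with
\[
|y-w(\tau)|>A(\tau-\tau_1)_+ .
\]
If $\tau>\tau_1$, then $y-w$ keeps its sign on $[\tau_1,\tau]$. So in all cases the earlier meetings of the particle with the piston took place before $\tau_1$.

If $y>w(\tau)$, then $y>w$ on all of $[0,\tau]$. There was no earlier meeting, and $F^-(\tau,y)=g(y)$.

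If $y<w(\tau)$, the particle comes from the right. At its previous meeting, if there is one, there are two possibilities. It may have been reflected, in which case it came from the right with a smaller velocity. Or it went through from the left, in which case it had no earlier meeting. By induction its initial velocity is at most $y$, and Lemma~\ref{lem:char} gives $F^+(\tau,y)\le g(y)$.

Inserting these facts in \eqref{P}, we obtain for almost every $\tau$
\[
\gamma\dot Y(\tau)\ge D(Y(\tau))-C(\tau-\tau_1)_+^3 .
\]
Since $D$ is continuous and $D(Y(\tau_1))>0$, the function $Y$ is still nondecreasing slightly beyond $\tau_1$, if $\tau_1<T$. Hence we may take $\tau_1=\bar\tau$, which proves the first two statements. Taking $\tau_1=0$, we see that particles with $|y-w|>A\tau$ have had no earlier meeting. This gives the last statement.
\end{proof}

\subsection{The fluid trapped in front of the piston}

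We now assume the hypotheses of Theorem~\ref{th:run}. We show that the piston reflects on its right side only particles which carry the value $F=0$.

On $[Y_0,\frac{1+Y_1}2]$ we use $w=c(Y)$ as a variable, and we set
\[
w_0=c(Y_0),\qquad S(w)=s(Y),\qquad S_0=S(w_0),\qquad Q(w)=w+S(w)-a,\qquad\theta(w)=\frac\gamma{c'(Y)\widehat D(Y)}.
\]
By Lemma~\ref{lem:small}, $|S'|\le CS/|\ln\gamma|$. So for small $\gamma$ the functions $w\pm S(w)$ are increasing. By \eqref{foot} and Lemma~\ref{lem:barrier} we have $0<Q\le2$, and in particular $\widehat D>0$. Equation \eqref{ode} reads $\mathrm d\tau=\theta(w)\dd w$.

For $v\in[a,c(Y_1)]$, define $w_+$ by $w_+-S(w_+)=v$. Define $w_-$ by $w_-+S(w_-)=v$ if $v\ge w_0+S_0$, and set $w_-=w_0$ otherwise. Then $w_-<v<w_+$, and a particle of velocity $v$ can be reflected only while $w_-\le w\le w_+$. If \eqref{ode} holds, the distance that a free particle gains on the piston during this period is
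\[
J(v)=\int_{w_-}^{w_+}(v-w)\,\theta(w)\dd w .
\]

\begin{lemma}\label{lem:J}
If $\gamma$ is small enough, then $\min J>0$ on $[a,c(Y_1)]$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $\gamma\to0$, uniformly in $v$ and $Y_0$. We have $\widehat D=2S^3\int_0^1r^2g(w+Sr)\dd r$. By convexity, $g'(y)\ge g(y)/(y-a)\ge g(y)/Q(w)$ for almost every $y\in(a,w+S(w))$. Hence
\[
\frac{\mathrm d}{\mathrm dw}\ln\widehat D\ge-\frac{3|S'|}S+\frac{1-|S'|}Q\ge\frac{1-o(1)}Q .
\]
Since $c'=1+O(\gamma)$ and $c''=O(\gamma)$, we get $(\ln\theta)'\le-1/(2Q)$. As $Q$ is increasing, it follows that
\[
\theta(w)\ge\theta(v)\Big(1+\frac{v-w}{2Q(v)}\Big)\ \text{ for }w\le v,\qquad\theta(w)\le\theta(v)\ \text{ for }w\ge v .
\]
With $\ell_\pm=|w_\pm-v|$, this gives
\begin{equation}\label{Jbound}
\frac{J(v)}{\theta(v)}\ge\frac{\ell_-^2-\ell_+^2}2+\frac{\ell_-^3}{6Q(v)} .
\end{equation}

If $v\ge w_0+S_0$, then $\ell_\pm=S(w_\pm)=S(v)+O(S(v)^2/|\ln\gamma|)$. Since $Q\le2$, the right-hand side of \eqref{Jbound} is at least $(\frac1{12}-o(1))S(v)^3$.

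If $a\le v<w_0+S_0$, then \eqref{foot} gives $\ell_-\ge\frac9{10}S_0$ and $Q(v)\le(\frac{11}{10}+o(1))S_0$, while $\ell_+=(1+o(1))S_0$. The right-hand side of \eqref{Jbound} is then at least
\[
\Big(-\frac{19}{200}+\frac{729}{6600}-o(1)\Big)S_0^2>0 .
\]
We conclude by the continuity of $J$.
\end{proof}

\begin{prop}\label{prop:run}
If $\gamma$ is small enough, $Y$ solves \eqref{ode} on $[0,\bar\tau]$.
\end{prop}

\begin{proof}
Since $c+s>a$ and $g$ is strictly increasing on $[a,1]$, we have $D>0$ on $[Y_0,Y_1]$. By Proposition~\ref{prop:mono}, $w$ is strictly increasing on $[0,\bar\tau]$ and $F^-(\tau,w+\sigma)=g(w+\sigma)$ for $\sigma>0$. It remains to show that $F^+(\tau,w-\sigma)=0$ for $0<\sigma<s$.

Assume that \eqref{ode} holds on $[0,\tau_1]$, which is trivially the case for $\tau_1=0$. We prove the required identity for $\tau\le\min(\tau_1+\delta,\bar\tau)$, with $\delta>0$ independent of $\tau_1$. The proposition follows by iteration.

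Consider a particle reflected on the right side at such a time $\tau$, and let $v$ be its initial velocity. By Lemma~\ref{lem:char}, it suffices to exclude $v>a$. Let $\tau''\le\tau$ be the time of its first reflection. As $w$ increases, a particle which leaves the piston towards the left never comes back. So this first reflection takes place on the right side, and $v<w(\tau'')<w_+$.

Let $\tau_-<\tau''$ be the time at which $w=w_-$. At time $\tau_-$ the particle is not on the left of the piston. Indeed, it is faster than the piston on $[0,\tau_-]$. And either it started on the right, or it went through at a time when $w+S(w)\le v$, that is, no later than $\tau_-$. Since it meets the piston at time $\tau''$,
\[
\int_{\tau_-}^{\tau''}\big(v-w(\tau')\big)\dd\tau'\le0 .
\]
Before $\tau_1$ we have $\mathrm d\tau'=\theta(w)\dd w$. Between $\tau_1$ and $\tau''$, both $\tau'$ and $w$ vary by $O(\delta)$, and $\theta$ is bounded. Therefore the last integral is at least
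\[
\int_{w_-}^{w(\tau'')}(v-w)\theta(w)\dd w-C\delta\ \ge\ J(v)-C\delta .
\]
By Lemma~\ref{lem:J}, this is positive if $\delta$ is small enough, a contradiction.
\end{proof}

\section{End of the proofs of Theorems~\ref{th:main}, \ref{th:climb} and~\ref{th:run}}\label{sec:end}

Parts $(i)$ and $(ii)$ of Theorem~\ref{th:main} are Propositions~\ref{prop:loc} and~\ref{prop:P}. If $\gamma<0$, then $s=0$, so every limit satisfies $Y\equiv Y_0$. This gives $(iii)$.

For Theorem~\ref{th:climb}, note that $|c|<1$ on $(-Y_*,Y_*)$, since $c$ is odd and increasing there and $c(Y_*)<Y_*$. So $s$ and $D$ are positive on this interval. Fix $Y_2\in(Y_1,Y_*)$ and $T>\gamma\int_{Y_0}^{Y_2}\mathrm dY/D$. By Proposition~\ref{prop:mono} and the bounds $g(-1)\le F\le g(1)$, every limit trajectory satisfies
\[
D(Y)\le\gamma\dot Y\le\tfrac23\big(g(1)-g(-1)\big)s(Y)^3
\]
until it reaches $Y_2$, which it does before time $T$. It therefore crosses $Y_1$, while strictly increasing, at a time which lies between the two bounds of the theorem. By uniform convergence, along the corresponding subsequence $t_1$ is eventually finite and $\beta t_1$ converges to this time. Every sequence has such a subsequence, so the bounds on $\beta t_1$ follow. The remaining statements are contained in Proposition~\ref{prop:mono}.

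Finally, under the hypotheses of Theorem~\ref{th:run}, $\widehat D$ is continuous and positive on $[Y_0,Y_1]$. Hence \eqref{ode} has a unique solution until it reaches $Y_1$, which takes a finite time. Take $T$ larger than this time. By Proposition~\ref{prop:run}, all the limits given by Theorem~\ref{th:main} coincide with this solution until it reaches $Y_1$, so the whole family converges. \qed

\appendix

\section{Appendix}

We prove the estimate for free transport used in Lemma~\ref{lem:mix}.

\begin{lemma}\label{lem:free}
Let $f_0\in L^\infty(\cS)$ and $f(t,x,y)=f_0(x-ty,y)$. There is an absolute constant $C$ such that, for all $\Lambda\ge1$,
\[
\int_0^\Lambda\!\!\int_{0<x<\Lambda}|K_2[f(t)]|^2\dd\bx\dd t\le C\Lambda\|f_0\|_{L^\infty}^2 .
\]
\end{lemma}

\begin{proof}
Assume first that $f_0\in L^2$. Let $\lambda_j=j\pi/2$. The functions $e_j(y)=\sin(\lambda_j(y+1))$, $j\ge1$, form an orthonormal basis of $L^2(-1,1)$. With the unitary Fourier transform in $x$,
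\[
\|K_2[f(t)]\|_{L^2}^2=\int_\R\sum_{j\ge1}\frac{k^2}{(k^2+\lambda_j^2)^2}\Big|\int_{-1}^1e^{-ikty}\hat f_0(k,y)e_j(y)\dd y\Big|^2\dd k .
\]
By Plancherel's theorem in $t$, the time integral of the last square is at most $2\pi|k|^{-1}\|\hat f_0(k,\cdot)\|_{L^2}^2$. Since $|k|(k^2+\lambda_j^2)^{-2}\le\lambda_j^{-3}$, we obtain
\[
\int_\R\|K_2[f(t)]\|_{L^2}^2\dd t\le C\|f_0\|_{L^2}^2 .
\]
In general, apply this inequality to $f_0\one_{|x|\le3\Lambda}$. For $t\le\Lambda$, the remaining part of $f$ is supported in $\{|x|\ge2\Lambda\}$. By \eqref{kernel}, it contributes at most $Ce^{-\Lambda}\|f_0\|_{L^\infty}$ to $|K_2[f]|$ on $\{0<x<\Lambda\}$.
\end{proof}

\end{document}
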